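\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{The fourth moment of newforms in the depth aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$, and let $f$ be an $L^2$-normalised newform of level $p^n$ with trivial central character and bounded spectral parameters. We prove unconditionally that $\|f\|_4^4$ tends to $3$ in weight zero and to $2$ in non-zero weight as $n\to\infty$. We also prove that $\|f\|_{4+\delta}$ stays bounded for an absolute constant $\delta>0$.
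\end{abstract}

\maketitle

\section{Introduction}

The random wave model predicts that automorphic forms with large parameters take Gaussian values, and the fourth moment is a basic test of this prediction. For Hecke--Maa{\ss} forms on $\mathrm{SL}_2(\Z)$ with spectral parameter $t_f\to\infty$, Ki \cite{Ki} proved that $\|f\|_4\ll_\eps t_f^\eps$, and very recently Zhu \cite{Zhu} proved that $\|f\|_4^4\to3$.

In the \emph{depth aspect}, the weight and the Laplace eigenvalue stay bounded, and the level is a growing power of a fixed prime $p$. Here Fischer \cite{Fischer} showed that $\|f\|_4\ll_{p,\eps}(p^n)^\eps$ when $p$ is odd. We find the limit of the fourth moment, and we obtain a sharp bound beyond the exponent $4$. Norms are taken with respect to the hyperbolic probability measure $\mu$, and a holomorphic form of weight $k$ is multiplied by $y^{k/2}$. Put $C_0=3$ and $C_k=2$ for $k\neq0$. These are the fourth absolute moments of a real and of a complex standard Gaussian.

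\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ with the following property. Let $p$ be any prime, and let $f$ be an $L^2$-normalised holomorphic or Maa{\ss} newform of weight $k$ for $\Gamma_0(p^n)$, with trivial central character and bounded spectral parameters. Then
\[
\|f\|_4^4=C_k+O(n^{-\delta})\qquad\text{and}\qquad \|f\|_{4+\delta}\ll1 .
\]
The implied constants depend only on $p$ and on the bound for the spectral parameters.
\end{theorem}

\noindent
Interpolation with Saha's bound $\|f\|_\infty\ll(p^n)^{1/4+\eps}$ \cite{Saha} gives
\[
\|f\|_r\ll(p^n)^{\frac14-\frac{4+\delta}{4r}+\eps}\qquad(r\geq4+\delta),
\]
which improves the exponent $\frac14-\frac1r$ of \cite{Fischer}. The asymptotic formula also holds with a weight, whose level may be almost as large as that of $f$.

\begin{theorem}\label{weighted}
Let $f$ be as above, let $0\leq j\leq n/2$, and let $F$ be a measurable function on $\Gamma_0(p^{2j})\backslash\mathbb H$ with $|F|\leq1$. Then
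\[
\int_{\Gamma_0(p^n)\backslash\mathbb H}F(p^{\lceil n/2\rceil-j}z)|f(z)|^4\,d\mu=C_k\int F\,d\mu+O\bigl(n^{-\delta}+p^{-\delta(n-2j)}\bigr).
\]
\end{theorem}

Before \cite{Zhu}, the Gaussian fourth moment was known in the spectral aspect under the Lindel\"of hypothesis \cite{BK}, and unconditionally for dihedral forms \cite{HK}. The constant $2$ was conjectured in the weight aspect in \cite{BKY}. We know of no earlier asymptotic formula for individual newforms in the depth aspect.

Zhu's proof rests on a mean square estimate for shifted convolution sums that saves a power of the logarithm of the shift. It uses Lindenstrauss's quantum unique ergodicity theorem for bounded shifts. Fischer's proof rests on explicit formulas for the $p$-adic Whittaker newvector. Our argument uses none of these inputs, and we now describe it.

Let $q=p^{\lceil n/2\rceil}$. After balancing as in \cite{Fischer}, the newform is invariant under the principal congruence subgroup $K(q)$. For a power $R\leq\sqrt q$ of $p$, we keep only its Fourier frequencies that are $1$ modulo $R$, normalise, and average the squared modulus over $K(R)$. The result $\Theta_R$ has mean one, and is a microlocal lift at resolution $1/R$ in the spirit of \cite{Nelson,HNS}. The Fourier expansion gives roughly $\|\Theta_R\|_2^2\ll R$, which is the strength of Fischer's theorem. To go further we take three steps.

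\begin{enumerate}
\item[(i)] Local arguments at $p$ reduce both theorems to a saving over this bound. One of them is an exact form of Zygmund's observation \cite{Zygmund} that four points of a conic with sum zero occur in opposite pairs. The same pairing produces the constant $3$ in \cite{Zhu}.

\item[(ii)] We save a power of $R$. Although $\Theta_R$ is not a Hecke eigenfunction, its square root satisfies $\Theta_R^{1/2}\leq\mathcal A\,\Theta_R^{1/2}$ for a positive combination $\mathcal A$ of Hecke operators. If $\Theta_R$ were as concentrated as the Fourier expansion allows, then much of its spectral mass would lie on the few representations where $\mathcal A$ is not small. Subconvexity for $\mathrm{GL}_1$ and $\mathrm{GL}_2$ rules this out. This is the main new idea. Hecke relations were used to prevent concentration of mass, in a different way, in \cite{BL}.

\item[(iii)] For small $R$ we save a power of $n$ by the method of Holowinsky and Soundararajan \cite{HS}. That method was recently freed from the Ramanujan conjecture by Huang \cite{Huang}, Thorner and Zenz \cite{Zenz}. Our Lemma \ref{pairs} is a version in residue classes of \cite[Proposition 4.1]{Huang}, and uses H\"older's inequality in the same way.
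\end{enumerate}

\begin{remark}
The prime $p$ is fixed throughout, and we prove nothing about prime level. Our $\delta$ is very small. The error term is logarithmic in the level because of step (iii).
\end{remark}

\subsection{Structure of the paper}
Sections \ref{s:classical} and \ref{s:adelic} collect the global preliminaries, and Section \ref{s:local} contains the local theory. In Section \ref{s:dyadic} we deduce both theorems from Proposition \ref{key}, which bounds $\Theta_R$. Section \ref{s:sums} treats sums of Hecke eigenvalues. In Sections \ref{s:fourier} and \ref{s:L} we estimate $\Theta_R$ by its Fourier and spectral expansions. Section \ref{s:amp} carries out step (ii), and Section \ref{s:end} completes the proof.

\subsection{Asymptotic notation}
Implied constants may depend on $p$, on the bound for the spectral parameters, and on quantities declared to be fixed. The number $\eps>0$ is fixed and arbitrarily small, and may change between occurrences. We assume that $n$ is large, since only finitely many forms have bounded $n$. The letter $\ell$ denotes a prime other than $p$. The letters $R,S,L$ denote powers of $p$, except in the symbol for an $L$-function.

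\section{Classical automorphic forms}\label{s:classical}

Let $\pi$ be the cuspidal representation of $\mathrm{PGL}_2(\A)$ generated by $f$. For non-zero $m\in\Z[1/p]$, let $m'$ be the prime-to-$p$ part of $|m|$, and let $\lambda(m)$ be the $m'$-th Hecke eigenvalue of $f$. In particular $\lambda(p)=1$ by convention. We write $\lambda(\ell)=\alpha_\ell+\alpha_\ell^{-1}$ with $1\leq|\alpha_\ell|\leq\ell^{7/64}$ \cite{Kim}. A superscript $(p)$ removes the Euler factor at $p$. Put
\[
\Lambda=L^{(p)}(1,\ad\pi),\qquad \Delta=\exp\Bigl(\sum_{\ell\leq q}\frac{\max(0,1-\lambda(\ell)^2)}{\ell}\Bigr),
\]
so that $1\leq\Delta\ll n$. Let $M(x)=\sum_{1\leq m\leq x}\lambda(m)^2$, and let $M'(x)$ be the same sum restricted to $p\nmid m$. The following lemma has analogues at level one in \cite[\S2]{Huang} and \cite[\S2]{Zhu}.

\begin{lemma}\label{hecke}
For $x,y\geq1$ we have:
\begin{enumerate}
\item $\sum_{\ell\leq x}|\alpha_\ell|^8\ell^{-1}\log\ell\ll\log(qx)$;
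\item $\Lambda\gg\exp\bigl(\sum_{\ell\leq q}(\lambda(\ell)^2-1)/\ell\bigr)$;
\item $M(x/y)\ll y^{-1/2}\log(2y)\,M'(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \cite[Lemmas 2.1 and 2.3]{ST}, a unitary cuspidal representation $\Pi$ of bounded rank satisfies $\sum_{\ell\leq x}|\lambda_\Pi(\ell)|^2\ell^{-1}\log\ell\ll\log(2xC(\Pi))$, where $C(\Pi)$ is the analytic conductor. Apply this to the cuspidal constituents of $\mathrm{Sym}^4\pi$ \cite{Kim}, and use $|\alpha_\ell|^8\ll1+\lambda(\ell^4)^2$.

(2) Let $s_0=1+1/\log q$. By positivity and (1),
\[
\log\bigl(\zeta^{(p)}(s_0)L^{(p)}(s_0,\ad\pi)\bigr)\geq\sum_{\ell\leq q}\frac{\lambda(\ell)^2}{\ell^{s_0}}=\sum_{\ell\leq q}\frac{\lambda(\ell)^2}{\ell}+O(1).
\]
The function $L(s,\ad\pi)$ has no zero in a disc of radius $\gg1/\log q$ about $1$ \cite{HL,HR}. This includes dihedral $\pi$, because only finitely many quadratic characters are unramified outside $p$. The Hadamard product therefore gives $(L'/L)(s,\ad\pi)\ll\log q$ on $[1,s_0]$, and so $L^{(p)}(s_0,\ad\pi)\asymp\Lambda$.

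(3) Let $\tilde\lambda$ satisfy the Hecke relations at every prime, with $\tilde\lambda(\ell)=\lambda(\ell)$ and $\tilde\lambda(p)=0$. Its summatory function of squares is $\tilde M(x)=\sum_{i\geq0}M'(x/p^{2i})$. Soundararajan \cite[Theorem 3]{Sound} proves that $\tilde M(x/y)\ll y^{-1/2}\log(2y)\tilde M(x)$. Taking for $y$ a large fixed power of $p^2$ shows that $\tilde M(x)\ll M'(x)$. Finally $M(x)=\tilde M(x)+\tilde M(x/p)$.
\end{proof}

Parts (1) and (2) imply
\begin{equation}\label{Delta}
\Lambda^{-1}\ll\Delta,\qquad \exp\Bigl(\sum_{\ell\leq q^3}\frac{|\lambda(\ell)^2-1|}{\ell}\Bigr)\ll\Lambda\Delta^2 .
\end{equation}
For $1\leq z\leq q^3$ and $U=\log(q^3)/\log(2z)$, part (1) and H\"older's inequality give
\begin{equation}\label{U}
\sum_{\ell\leq z}\frac{|\alpha_\ell|^6\log\ell}{\ell\log(2z)}+\sum_{z<\ell\leq q^3}\frac{|\alpha_\ell|^6}{\ell}\ll U^{4/5}.
\end{equation}

\section{Balancing and adelisation}\label{s:adelic}

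Let $G=\mathrm{PGL}_2$ and $\X=G(\Q)\backslash G(\A)/\prod_\ell G(\Z_\ell)$, with its invariant probability measure. Write $n(x)$ and $n^-(x)$ for the upper and lower unipotent matrices, and $a(y)=\mathrm{diag}(y,1)$. Let $\M=M_2(\Z_p)$, $K=G(\Z_p)$ and $A=a(\Z_p^\times)$. For $L>1$, let $K(L)$ be the image of $1+L\M$ in $K$, and put $A(L)=a(1+L\Z_p)$ and $N(L)=n(L\Z_p)$. We set $K(1)=K$ and $A(1)=A$. Averaging over a compact subgroup $H$ is denoted by $P_H$, and
\[
P_L=P_{K(L)},\qquad Q_L=P_L-P_{L/p}.
\]

Let $\psi$ be the standard character of $\A/\Q$. We realise $\pi_p$ in its Kirillov model with
\[
(n(b)a(y)w)(t)=\psi(bt/q)\,w(ty),\qquad \|w\|^2=\int|w(t)|^2\,d^\times t,
\]
where $\Z_p^\times$ has measure one. Then $v=\mathbf 1_{\Z_p^\times}$ is the translate of the newvector by $a(q)$. It is fixed by $A$, by $N(q)$ and by $n^-(p^nq^{-1}\Z_p)$, and hence by $K(q)$.

Let $\phi_0$ be the adelisation of $f$, translated by $a(q)$ at $p$. It corresponds to $f(z/q)$. If $k=0$, we scale $\phi_0$ to be real and put $\phi=\phi_0$. If $k\neq0$, we put $\phi=\sqrt2\operatorname{Re}\phi_0$, which lies in $\pi$ because $\pi$ is self-conjugate. In both cases $\phi$ is a \emph{real} unit vector with component $v$ at $p$. Averaging over $\mathrm{SO}(2)$ shows that $\|\phi\|_r\asymp\|f\|_r$ for fixed $r$, and that
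\begin{equation}\label{real}
\int_\X F\phi^4=\frac{3}{C_k}\int_\X F|\phi_0|^4\qquad\text{if $F$ is $\mathrm{SO}(2)$-invariant.}
\end{equation}

For $w\in\pi_p$, let $\phi_w$ be the form obtained from $\phi$ by replacing $v$ with $w$. For $x\in\A/\Q$, $y>0$, $\theta\in\mathrm{SO}(2)$ and $\kappa\in K$, we have
\begin{equation}\label{expansion}
\phi_w(n(x)a(y)\theta\kappa)=\sum_{0\neq m\in\Z[1/p]}\frac{\lambda(m)}{\sqrt{\Lambda m'}}\,W(a(my/q)\theta)\,(\kappa w)(m)\,\psi(mx/q).
\end{equation}
The archimedean Whittaker function $W$ has norm $\asymp1$, by the Rankin--Selberg formula for $\|\phi\|_2$. Its parameters lie in a compact set and satisfy the Kim--Sarnak bound. Therefore, with $\omega(t)=\min(|t|^{3/4},|t|^{-20})$,
\begin{equation}\label{W}
|W(a(t)\theta)|^2\ll\frac{\omega(t)}{(1+|t|)^2},\qquad \int_{|t|\geq1}\int_{\mathrm{SO}(2)}|W(a(t)\theta)|^2\,d\theta\,\frac{dt}{t^2}\gg1 .
\end{equation}

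Let $\Sg(y_0)$ be the set of $(x,y,\theta,\kappa)$ as above with $y\geq y_0$, with the measure $\frac3\pi y^{-2}dx\,dy\,d\theta\,d\kappa$. The height $\hgt$ of a point of $\X$ is the largest imaginary part in the corresponding $\mathrm{SL}_2(\Z)$-orbit. The set $\Sg(1/2)$ covers $\X$, and $\Sg(H)$ is identified with $\{\hgt\geq H\}$ for $H\geq1$. The multiplicity of $\Sg(1/Y)\to\X$ counts primitive vectors of length at most $\sqrt Y$ in a unimodular lattice. For $Y\geq1$ it is $O(Y)$ everywhere, and for large $Y$ it is $\gg Y$ at points of height at most $\sqrt Y$.

The residual spectrum of $L^2(\X)$ is spanned by at most four functions $\chi\circ\det$ with $\chi^2=1$, and only the constant is $A$-invariant. We write $F^\circ$ for $F$ minus its residual projection, and $F^N$ for the constant term of $F$. Then
\begin{equation}\label{constant}
\|(F^\circ)^N\|_{L^2(\Sg(0))}\ll\|F^\circ\|_2 .
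\end{equation}
Indeed, taking the constant term is adjoint to forming pseudo-Eisenstein series. The latter map is bounded modulo the residual spectrum, because the intertwining operators are unitary on the critical line.

\section{Localised vectors}\label{s:local}

For $p^2\leq R\leq\sqrt q$ and $u\in\Z_p^\times$, let $V_{R,u}\subset\pi_p$ be the space of functions that are supported on $u+R\Z_p$ and invariant under $1+(q/R)\Z_p$. It has dimension $d_R=q/R^2$ and contains $v_{R,u}=\mathbf 1_{u+R\Z_p}$. We abbreviate $V_{R,1}$ to $V_R$.

Fix a sufficiently large power $R_0$ of $p$. We call $R$ \emph{admissible} if $R_0\leq R\leq\sqrt q/R_0$. Matrices over $\Q_p$ carry the maximum norm.

\begin{lemma}\label{eigen}
There is $c\in\Z_p$ of valuation $0$ or $1$ such that the following holds with $\xi_u=\left(\begin{smallmatrix}0&c/u\\u&0\end{smallmatrix}\right)$ and $\xi=\xi_1$.
\begin{enumerate}
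\item $V_{R,u}$ is the full eigenspace on which $1+X$ acts by $\psi(\tr(\xi_uX)/q)$ for all $X\in(q/R)\M$. It is an irreducible representation of $K(R)$.
\item If $pR\leq\sqrt q$, then $\xi\in G(\Q_p)$ preserves $V_R$, and $\xi v_{R,u}=\epsilon v_{R,1/u}$ for a sign $\epsilon$ that depends only on $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By definition, $V_{R,u}$ is a joint eigenspace for $N(q/R)$ and $A(q/R)$. It is irreducible under $N(R)A(R)$, since $N(R)$ separates the classes modulo $q/R$ and $A(R)$ permutes them transitively. The vector $v_{R,u}$ is the projection of $v$ to an eigenspace of $N(q/R)$, so it is $K(q)$-invariant. Its $N(R)$-translates span $V_{R,u}$, so this whole space is $K(q)$-invariant.

The groups $K(R)\supset K(q/R)$ commute with $K(q/R)$ modulo $K(q)$. Hence $n^-(b)$, for $b\in(q/R)\Z_p$, preserves $V_R$ and acts on it by a scalar $\psi(c_Rb/q)$. Conjugation by $A$ shows that it acts on $V_{R,u}$ by $\psi(c_Rb/uq)$. Each $v_{R,u}$ is a sum of the corresponding vectors at the largest level, so one value $c$ serves for every $R$. It also follows that $K(R)$ preserves $V_{R,u}$.

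Finally, $n^-(b)$ fixes $v$ exactly when $cb\in q\Z_p$. Since the conductor is exactly $p^n$, the valuation of $c$ is that of $q^2/p^n$.

(2) The element $\xi$ is an Atkin--Lehner involution for $v$, so $\xi v=\epsilon v$. We have $\xi n(b)\xi^{-1}=n^-(b/c)$. Thus $\xi v_{R,u}$ is the component of $\epsilon v$ on which $n^-(b/c)$ acts by $\psi(ub/q)$ for $b\in(q/R)\Z_p$. By (1) at level $pR$, this component is $\epsilon v_{R,1/u}$.

For $b\in R\Z_p$ we get $\xi n(b)v_{R,1}=\epsilon n^-(b/c)v_{R,1}$. This lies in $V_R$, because $n^-(b/c)$ commutes with $\xi$ modulo $R$.
\end{proof}

For $\kappa\in K$, the space $\kappa V_R$ is the eigenspace attached to $\kappa\xi\kappa^{-1}$ modulo $R$. It is therefore equal or orthogonal to $V_R$, according as $\kappa$ does or does not commute with $\xi$ modulo $R$. In particular $V_R$ is preserved by the image $T$ in $K$ of $\Z_p^\times+p\Z_p\xi$. Let $\Pi_R$ be the orthogonal projection onto $V_R$.

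\begin{lemma}\label{trace}
Let $R$ be admissible and $1+Y\in\mathrm{GL}_2(\Z_p)$, where $Y$ is nilpotent or anticommutes with $\xi$. Then $\tr(\pi_p(1+Y)\Pi_R)=0$ unless $\|Y\|\ll R/q$.
\end{lemma}

\begin{proof}
There is a fixed power $C$ of $p$ with $\|[\xi,Y]\|\geq\|Y\|/C$. For nilpotent $Y$ this follows by compactness, and otherwise $[\xi,Y]=2\xi Y$. Suppose that $\|Y\|=1/S$ with $S\leq q/(pCR)$. We may assume that $1+Y$ preserves $V_R$, and then $S\geq R/C$.

Let $Z\in\frac{q}{pCS}\M$, so that $1+Z\in K(R)$. Since $R\geq pC^2$, the group commutator of $1+Y$ and $1+Z$ is $1+[Y,Z]$ modulo $q$. It acts on $V_R$ by the scalar $\psi(\tr([\xi,Y]Z)/q)$, which is different from $1$ for a suitable $Z$. So the operator $1+Y$ on $V_R$ is conjugate to a non-trivial multiple of itself, and has trace zero.
\end{proof}

Let $(w_i)$ be an orthonormal basis of $V_R$. For $\kappa\in K$, put
\[
D_\kappa(t)=\frac1{d_R}\sum_i|(\kappa w_i)(t)|^2,
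\]
and let $m_\kappa$ be the lower left entry of $\kappa\xi\kappa^{-1}$.

\begin{lemma}\label{density}
Let $R$ be admissible. Then $D_\kappa(t)=0$ unless $t\in m_\kappa+R\Z_p$, and
\[
D_\kappa(t)\ll R\max(|t|_p,R/q).
\]
The space $\kappa V_R$ has an orthonormal basis of functions each supported in one class modulo $q/R$. For random $\kappa\in K$, the entry $m_\kappa$ lies in any given class modulo $R$ with probability $O(1/R)$.
\end{lemma}

\begin{proof}
The support condition comes from the action of $N(q/R)$, and the basis comes from diagonalising $N(R)$. For $t_0\in\Z_p$, Lemma \ref{trace} gives
\[
\int_{t_0+q\Z_p}D_\kappa(t)\,d^\times t=\frac1{d_R}\int_{\Z_p}\psi(-bt_0/q)\tr\bigl(\pi_p(\kappa^{-1}n(b)\kappa)\Pi_R\bigr)\,db\ll\frac Rq .
\]
The function $D_\kappa$ is constant on $t_0(1+R\Z_p)$, which meets $t_0+q\Z_p$ in a set of measure $\gg\min(1/R,1/(q|t_0|_p))$. This proves the bound.

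If $\kappa$ has bottom row $(x,y)$, then $m_\kappa=(y^2-cx^2)/\det\kappa$. By Hensel's lemma, this is divisible by $p^s$ with probability $O(p^{-s})$. Left translation by $A$ shows that its distribution is invariant under $\Z_p^\times$.
\end{proof}

The last local lemma says that $T$-invariant and $A$-invariant vectors are almost orthogonal.

\begin{lemma}\label{angle}
Let $w$ be a $T$-invariant vector in a unitary representation of $K$. For all $R\geq1$ and $L\geq p$, we have $\|P_{A(R)}Q_Lw\|^2\ll(R/L)\|Q_Lw\|^2$.
\end{lemma}

\begin{proof}
We may assume that $w=Q_Lw$, that $L$ is large and that $R<L$. Let $w'$ be the component of $w$ for a character $\chi$ of $A/A(R)$. It suffices to show that $|\langle w,w'\rangle|\ll L^{-1/2}\|w\|\|w'\|$.

Let $S$ be maximal with $S^2\leq L$. Decompose both vectors under the characters $1+X\mapsto\psi(\tr(\eta X)/L)$ of $K(L/S)$. Here $\eta\in M_2(\Z/S)$ has trace zero and is non-zero modulo $p$. If $w_\eta\neq0$, then $\tr(\eta\xi)=0$. If $w'_\eta\neq0$, then $\eta_{11}$ equals a class $x$ that is determined by $\chi$ and divisible by $p$. The characters common to both vectors therefore have the form
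\[
\eta=\begin{pmatrix}x&-cy\\y&-x\end{pmatrix},\qquad y\in(\Z/S)^\times .
\]
Since $\det\eta=cy^2-x^2$, each conjugacy class contains $O(1)$ of them.

The $A$-orbit of such an $\eta$ has size $\gg S$. So does its $T$-orbit, because $[\xi,\eta]$ has upper left entry $2cy$. Now $\|w_\eta\|$ is constant on $T$-orbits, and $\|w'_\eta\|$ is constant on $A$-orbits. Hence the common characters carry a proportion $O(1/S)$ of $\|w\|^2$ and of $\|w'\|^2$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Dyadic decomposition}\label{s:dyadic}

Write $\phi_{R,u}$ for the form attached to $v_{R,u}$, and put $\Phi_R=\phi_{R,1}/\|\phi_{R,1}\|_2$ and $\Phi_1=\phi$. The forms $\phi_{R,u}$ are $A$-translates of each other, with sum $\phi$. Since $\phi$ is real, $\overline{\phi_{R,u}}=\phi_{R,-u}$. By Lemma \ref{eigen}, we have for $R\leq S$ and $p^2\leq S\leq\sqrt q$
\begin{equation}\label{square}
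P_{q/S}|\Phi_R|^2=P_{A(R)}|\Phi_S|^2,\qquad P_{q/S}\phi^2=\sum_{u\in(\Z/S)^\times}|\phi_{S,u}|^2 .
\end{equation}
For admissible $R$ we define
\[
\Theta_R=\frac1{d_R}\sum_i|\phi_{w_i}|^2=P_R|\Phi_R|^2,
\]
where the second equality is Schur orthogonality. This function is non-negative and $T$-invariant, and has mean one. Its residual part is bounded by $4$ pointwise. Our main task is to prove the following estimates.

\begin{proposition}\label{key}
There is an absolute constant $0<\delta<1$ such that, for admissible $R$,
\[
\|\Theta_R^\circ\|_2^2\ll R\,(nR)^{-\delta},\qquad \|\Theta_R\|_3\ll n^2R,\qquad\|\Theta_R\|_\infty\ll q^2 .
\]
\end{proposition}

In this section we deduce the theorems from it, possibly with a smaller $\delta$. The functions $\Theta_R$ directly control the components $Q_L\phi^2$ with $L$ up to about $\sqrt q$. For larger $L$ we use
\[
\Omega_S=\sum_i\phi_{\xi w_i}\overline{\phi_{w_i}},
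\]
where $(w_i)$ is an orthonormal basis of $V_S$. Let $e=\gcd(2,p)$.

\begin{lemma}\label{Omega}
For admissible $S$, the function $\Omega_S$ is $T$-invariant, and
\[
P_{A(S)}\Omega_S=\epsilon e\,P_{A(S)}|\Phi_{eS}|^2,\qquad \|\Omega_S\|_2^2\ll d_S\|\Theta_S\|_2^2 .
\]
\end{lemma}

\begin{proof}
For $x\in\X$, define $w_x\in V_S$ by $\phi_w(x)=\langle w,w_x\rangle$ for $w\in V_S$. Then $\|w_x\|^2=d_S\Theta_S(x)$. For $\kappa\in TK(S)$ we have $\Omega_S(x\kappa)=\langle J_\kappa w_x,w_x\rangle$, where $J_\kappa$ is the operator $\kappa\xi\kappa^{-1}$ on $V_S$. This gives the $T$-invariance.

We have $a(t)\xi a(t)^{-1}=a(t^2)\xi$. So the average of $J_\kappa$ over $A(S)$ is $\xi$ followed by the projection onto the $A(eS)$-invariants of $V_S$. These are spanned by the $e$ vectors $v_{eS,u}$ with $u\equiv1\bmod S$, on which $\xi$ acts by $\epsilon$. The identity follows.

Schur's test for the Gram matrix of the operators $J_\kappa$ gives
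\[
\int_{K(S)}|\langle J_\kappa w_x,w_x\rangle|^2\,d\kappa\leq\|w_x\|^4\int_{K(S)}|\tr(J_\kappa J_1^{-1})|\,d\kappa,
\]
where $d\kappa$ is the probability measure. Write $\kappa=(1+Y)t$, where $t=\frac12(\kappa+\xi\kappa\xi^{-1})$ commutes with $\xi$ and $Y$ anticommutes with $\xi$. Then $\|Y\|\asymp\|[\xi,\kappa]\|\ll1/S$, and $Y^2$ is a scalar. In $G(\Q_p)$ we have
\[
\kappa\xi\kappa^{-1}\xi^{-1}=(1+Y)(1-Y)^{-1}=1+2Y/(1+Y^2).
\]
By Lemma \ref{trace}, the trace vanishes unless $\|[\xi,\kappa]\|\ll S/q$. This event has probability $O((S^2/q)^2)=O(d_S^{-2})$, and the trace is always at most $d_S$. Hence the left side is $O(d_S\Theta_S(x)^2)$, and we integrate over $x$.
\end{proof}

\begin{lemma}\label{levels}
Assume Proposition \ref{key}. For $pR_0\leq R\leq q^{1/4}$ we have
\begin{gather*}
\|P_{q/R}\phi^2-1\|_2^2\ll n^{-\delta}+R^{-\delta},\qquad\|P_{q/R}\phi^2-P_R\phi^2\|_2^2\ll R^{-\delta},\\
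\sum_{u\in(\Z/R)^\times}\|\phi_{R,u}\|_4^4\ll R^{-\delta}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $R'\in\{1,R\}$ and $F=|\Phi_{R'}|^2$. For admissible $L\geq R'$, equation \eqref{square} gives $P_LF=P_{A(R')}\Theta_L$. If also $L>R_0$, then $Q_L$ annihilates the residual spectrum, and Lemma \ref{angle} gives
\begin{equation}\label{low}
\|Q_LF\|_2^2\ll\frac{R'}L\|\Theta_L^\circ\|_2^2\ll R'(nL)^{-\delta}.
\end{equation}

Now let $\sqrt q/R_0<L\leq\min(q/R,q/pR')$. Let $S$ be the largest admissible number with $S\leq q/pL$. Then $S\geq R'$, $S\asymp q/L$ and $L\leq q/eS$. By \eqref{square} and Lemma \ref{Omega}, we have $P_LF=\epsilon e^{-1}P_LP_{A(R')}\Omega_S$. Lemma \ref{angle} now gives
\begin{equation}\label{high}
\|Q_LF\|_2^2\ll\frac{R'd_S}{L}\|\Theta_S\|_2^2\ll\frac{R'}S\|\Theta_S\|_2^2\ll R'(q/L)^{-\delta}.
\end{equation}

Take $R'=1$, sum over $L$, and use $P_{R_0}\phi^2-1=P_A\Theta_{R_0}^\circ$. This proves the first two bounds.

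For the third, take $R'=R$. We have $\|P_RF\|_2^2=\|\Theta_R\|_2^2\ll R^{1-\delta}$, so \eqref{low} and \eqref{high} give $\|P_{q/pR}F\|_2^2\ll R^{1-\delta}$. The Cauchy--Schwarz inequality and \eqref{square} show that $F\leq pP_{q/pR}F$. Hence $\|\Phi_R\|_4^4\ll R^{1-\delta}$, and the sum in question is $\asymp R^{-1}\|\Phi_R\|_4^4$.
\end{proof}

\begin{lemma}\label{pairing}
If $R\geq R_0$ and $S=R^3\leq\sqrt q$, then
\[
P_{q/S}(\phi^4)=3P_{q/S}\Bigl((P_{q/R}\phi^2)^2-\sum_{u\in(\Z/R)^\times}|\phi_{R,u}|^4\Bigr).
\]
\end{lemma}

\begin{proof}
Expand $\phi^4$ as the sum of the products $\phi_{S,s_1}\phi_{S,s_2}\phi_{S,s_3}\phi_{S,s_4}$. By Lemma \ref{eigen}, the operator $P_{q/S}$ keeps exactly the terms with $\sum s_i\equiv c\sum s_i^{-1}\equiv0\bmod S$. These congruences imply
\[
c(s_1+s_2)(s_1+s_3)(s_1+s_4)\equiv0\bmod S .
\]
So at least one of the three brackets is divisible by $R$. They cannot all be, since their sum is $2s_1$ modulo $S$. The terms in which a given bracket is divisible by $R$ contribute $P_{q/S}(\sum_u\phi_{R,u}\phi_{R,-u})^2$. The terms in which two given brackets are divisible by $R$ contribute $P_{q/S}\sum_u\phi_{R,u}^2\phi_{R,-u}^2$. Apply inclusion--exclusion and \eqref{square}.
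\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted} and of the asymptotic formula in Theorem \ref{main}]
The function $F(z/p^j)$ defines a function $\tilde F$ on $\X$ that is invariant under $\mathrm{SO}(2)AK(p^j)$. The integral in the theorem is $\int\tilde F|\phi_0|^4$. Let $R$ be maximal with $R^3\leq\min(q/p^j,\sqrt q)$. If $R\geq pR_0$, then Lemmas \ref{pairing} and \ref{levels} give
\[
\int\tilde F\phi^4=3\int\tilde F+O(n^{-\delta/2}+R^{-\delta/2}),
\]
and we conclude by \eqref{real}. The case $j=0$ and $F=1$ is the asymptotic formula of Theorem \ref{main}. It shows that $\|f\|_4\ll1$, which settles the remaining case $R<pR_0$.
\end{proof}

\begin{proof}[Proof of the bound for $\|f\|_{4+\delta}$]
We estimate level sets by separating high and low frequencies, in the manner of \cite{GMW}. It suffices to show that
\[
I(\alpha)=\int_{|\phi|>\alpha}\phi^4\ll\alpha^{-\delta'}
\]
for large $\alpha$ and an absolute $\delta'>0$.

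By \eqref{square} we have $\phi^2\leq SP_{q/S}\phi^2$ for $p^2\leq S\leq\sqrt q$. Taking $S=R_0$ gives $\phi^2\leq R_0d_{R_0}\|\Theta_{R_0}\|_\infty\ll q^3$, so we may assume that $\alpha\leq q^2$. Let $R$ be maximal with $R\leq\alpha^{1/12}$, and let $S=R^3$.

The set $E=\{P_{q/S}\phi^2>\alpha^2/S\}$ contains $\{|\phi|>\alpha\}$. It is $K(q/S)$-invariant and has measure at most $R^3/\alpha^2$. Lemma \ref{pairing} gives
\[
I(\alpha)\leq3\int_E(P_{q/R}\phi^2)^2 .
\]
By the first bound of Lemma \ref{levels}, we get $I(\alpha)\ll n^{-\delta}+R^{-\delta}+R^3\alpha^{-2}$. This suffices when $\alpha\leq n^{24}$. By the second bound, H\"older's inequality and $P_R\phi^2=P_A\Theta_R$, we get
\[
I(\alpha)\ll R^{-\delta}+(R^3\alpha^{-2})^{1/3}\|\Theta_R\|_3^2\ll R^{-\delta}+n^4\alpha^{-1/3}.
\]
This suffices when $\alpha\geq n^{24}$.
\end{proof}

\section{Sums of Hecke eigenvalues}\label{s:sums}

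We adapt the method of Erd\H{o}s, Shiu and Nair--Tenenbaum \cite{Shiu,NT}, with \eqref{U} in place of the Ramanujan conjecture. In this section, norms of functions of $r\in\Z/R$ refer to the uniform probability measure.

Let $\lambda_{\ad}$ denote the coefficients of $L^{(p)}(s,\ad\pi)$, and put $g(m)=\sum_{b\mid m'}|\lambda_{\ad}(b)|$. Then $g$ majorises both $\lambda^2$ and $|\lambda_{\ad}|$, and $g(\ell^i)\leq(i+1)^3|\alpha_\ell|^{2i}$. Lemma \ref{hecke}(1) and H\"older's inequality give $\sum_{\ell\leq x}|\alpha_\ell|^6/\ell\ll(\log qx)^{4/5}$. Bounding by Euler products, we obtain
\begin{equation}\label{crude}
\sum_{m\leq x}g(m)^3\ll x(qx)^\eps\quad(x\geq1),\qquad M(x)\ll x\Lambda\Delta^2\quad(x\leq q^3),
\end{equation}
where the second bound uses \eqref{Delta}.

\begin{lemma}\label{shiu}
Let $R\leq\sqrt q$, and put $\mathcal G(x,r)=\frac Rx\sum_{m\leq x,\ m\equiv r\,(R)}g(m)$. Then
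\[
\|\mathcal G(x,\cdot)\|_3\ll\begin{cases}(qx)^\eps(1+R/x)^{2/3}&\text{for all }x\geq1,\\ \Lambda\Delta^2&\text{for }q^{2/3}\leq x\leq q^3.\end{cases}
\]
\end{lemma}

\begin{proof}
The first bound follows from H\"older's inequality and \eqref{crude}.

For the second, let $m_z$ be the part of $m'$ composed of primes at most $z$. Let $z$ run through $x,x^{1/2},x^{1/4},\dots$, stopping at the first value below $2$. Define $U$ as in \eqref{U}, so that $U\asymp2^j$ at the $j$-th step, and put $\tau=1/(100\log2z)$. For each $m\leq x$, choose the largest $z$ with $m_z\leq x^{1/4}$. Either $z=x$ or $m_{z^2}>x^{1/4}$. In both cases $m_{z^2}^\tau\gg\exp(U/2400)$. Therefore
\begin{equation}\label{erdos}
g(m)\ll\sum_z\exp(-U/2400)\,\nu_z(m)\rho_z(m),
\end{equation}
where
\[
\nu_z(m)=\mathbf 1_{m_z\leq x^{1/4}}\,g(m_z)m_z^\tau,\qquad\rho_z(m)=g(m/m_z)(m_{z^2}/m_z)^\tau .
\]

Since $\ell^\tau\leq\exp(1/50)$ for $\ell\leq z^2$, the bound \eqref{U} gives for $X\leq q^3$
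\begin{equation}\label{rough}
\sum_{m\leq X}\rho_z(m)^3\leq X\prod_{z<\ell\leq q^3}\Bigl(1+O\Bigl(\frac{|\alpha_\ell|^6}\ell\Bigr)\Bigr)\leq X\exp(O(U^{4/5})).
\end{equation}

The sequence $g(\ell^i)\ell^{i\tau}$ increases with $i$. Hence $g(m_z)m_z^\tau=\sum_{b\mid m_z}g_\tau(b)$ with $g_\tau$ non-negative and multiplicative. For $\ell\leq z$ we have $g_\tau(\ell)=|\lambda(\ell)^2-1|+O(|\alpha_\ell|^2\tau\log\ell)$. Higher prime powers contribute a bounded factor by the Kim--Sarnak bound. So \eqref{Delta} and \eqref{U} give
\[
\sum_{b=b_z}\frac{g_\tau(b)}b\ll\Lambda\Delta^2\exp(O(U^{4/5})).
\]

Insert this divisor sum in \eqref{erdos}, and write $m=bm_1$. Then $\rho_z(m)=\rho_z(m_1)$, $p\nmid b$ and $x/b\geq x^{3/4}\geq R$. By H\"older's inequality and \eqref{rough}, the $L^3$-norm in $r$ of
\[
\frac Rx\sum_{m_1\leq x/b,\ bm_1\equiv r}\rho_z(m_1)
\]
is $\ll b^{-1}\exp(O(U^{4/5}))$. The sum over $b$ was bounded above, and the remaining sum over $z$ is $O(1)$.
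\end{proof}

\begin{lemma}\label{pairs}
Fix $0<\eta<1$ and $B>0$, and suppose that $\Delta\geq n^\eta$ and $R\leq n^B$. Let $h$ be a non-zero integer, $1\leq x\leq X$ and $q^{3/4}\leq X\leq q^2$. Then
\[
\Biggl\|\frac{R}{\Lambda\sqrt{xX}}\sum_{\substack{0<|m|\leq x,\ 0<|m+h|\leq X\\ m\equiv r\,(R)}}|\lambda(m)\lambda(m+h)|\Biggr\|_2\ll(h')^\eps\Bigl(\frac xX\Bigr)^{1/4}n^{-\eta^2/9}.
\]
\end{lemma}

\begin{proof}
H\"older's inequality and \eqref{crude} bound the left side by $q^\eps(x/X)^{1/3}$. This suffices when $x\leq\sqrt q$, so assume that $x>\sqrt q$.

Define $\nu_z$ and $\rho_z$ as before, with $|\lambda|$ in place of $g$. Choose the largest $z$ for which both $m_z$ and $(m+h)_z$ are at most $x^{1/4}$. As in \eqref{erdos}, we get
\[
|\lambda(m)\lambda(m+h)|\ll\sum_z\exp(-U/2400)\,\nu_z(m)\nu_z(m+h)\,\rho_z(m)\rho_z(m+h).
\]
In each class $r$, apply H\"older's inequality to $\frac Rx\sum_m$, with exponent $3/2$ for the factors $\nu_z$ and exponent $3$ for the factors $\rho_z$. The bound \eqref{rough} now holds for $\rho_z^6$. So the second H\"older factor has $L^3$-norm $\ll(X/x)^{1/6}\exp(O(U^{4/5}))$ in $r$.

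For the first factor, fix $m_z=b_1$ and $(m+h)_z=b_2$, which forces $(b_1,b_2)\mid h$. Then $m$ lies in one class modulo $R[b_1,b_2]\leq Rx^{1/2}$. It avoids two classes modulo each $\ell\leq z$ that does not divide $b_1b_2h$. By the upper bound sieve, the number of such $m$ is
\[
\ll\frac{x}{R[b_1,b_2]}\Bigl(\frac{\log n}{\log2z}\Bigr)^2 .
\]
We bound the sum over $b_1,b_2$ by an Euler product, in which each prime dividing $h'$ contributes a bounded factor. Using \eqref{U}, we find that the first H\"older factor is, uniformly in $r$,
\[
\ll(h')^\eps(\log n)^{4/3}\exp\Bigl(\frac43\sum_{\ell\leq q}\frac{|\lambda(\ell)|^{3/2}-1}{\ell}+O(U^{4/5})\Bigr).
\]
Here changing the range from $\ell\leq z$ to $\ell\leq q$ costs only a factor $(2U)^{O(1)}$.

Sum over $z$ and divide by $\Lambda$, using Lemma \ref{hecke}(2). For $t\geq0$ we have
\[
\tfrac43(t^{3/4}-1)-(t-1)\leq-\tfrac18\max(0,1-t)^2 .
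\]
By the Cauchy--Schwarz inequality,
\[
\sum_{\ell\leq q}\frac{\max(0,1-\lambda(\ell)^2)^2}{\ell}\geq\frac{(\log\Delta)^2}{\log n+O(1)}\geq\eta^2\log n-O(1).
\]
The lemma follows.
\end{proof}

\section{Estimating via the Fourier expansion}\label{s:fourier}

From now on $R$ is admissible and $\Theta=\Theta_R$. At the point $n(x)a(y)\theta\kappa$, put
\[
b(m)^2=\frac{\lambda(m)^2}{\Lambda m'}\,\omega(my/q)D_\kappa(m),\qquad\Sigma(y,r)=\sum_{0\neq m\equiv r\,(R)}\frac{R\lambda(m)^2}{\Lambda|m|}\,\omega(my/q).
\]
By Lemma \ref{density}, $b(m)$ is supported on integers $m\equiv m_\kappa\bmod R$. If $q/R\nmid m$, then $b(m)^2$ is $O(1)$ times the corresponding term of $\Sigma(y,m_\kappa)$. For the other $m$, the same lemma and \eqref{crude} give
\begin{equation}\label{exceptional}
\sum_{(q/R)\mid m}b(m)^2\ll q^{\eps-1}R^2\qquad(y\geq1/q).
\end{equation}

Compute $\Theta$ from \eqref{expansion} in the basis of Lemma \ref{density}. It is a Fourier series in the characters $\psi(hx/R)$ with $h\in\Z$, and its $h$-th coefficient is
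\begin{equation}\label{coefficient}
\ll\sum_mb(m)b(m+hq/R).
\end{equation}
The sum of $(1+|m|y/q)^{-2}$ over a class modulo $q/R$ is $O(1+R/y)$. So the Cauchy--Schwarz inequality and \eqref{W} give
\begin{equation}\label{pointwise}
\Theta\ll(1+R/y)\sum_mb(m)^2,\qquad\Theta^N\ll\sum_mb(m)^2 .
\end{equation}

\begin{lemma}\label{cubic}
We have $\|\Theta\|_\infty\ll q^2$ and $\int\Theta^3\ll\Delta^6R^{2+\eps}$.
\end{lemma}

\begin{proof}
We work on $\Sg(1/2)$. The first bound follows from \eqref{pointwise}, \eqref{exceptional} and \eqref{crude}.

For the second, bound two factors of $\Theta^3$ pointwise and integrate the third over $x$. Since $q^{\eps-1}R^2\leq R^{2\eps}$, Lemma \ref{density} gives
\[
\int\Theta^3\ll R^{2+\eps}+R^2\int_{1/2}^\infty\|\Sigma(y,\cdot)\|_3^3\,\frac{dy}{y^2}.
\]
With $X\geq1$ running over powers of $2$, we have
\[
\Sigma(y,r)\ll\Lambda^{-1}\sum_X\omega(Xy/q)\bigl(\mathcal G(X,r)+\mathcal G(X,-r)\bigr).
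\]
The $L^3$-norm of $\omega(Xy/q)$ for the measure $y^{-2}dy$ on $y\geq1/2$ is $\ll\min((X/q)^{1/3},(q/X)^{20})$. Apply Minkowski's inequality and Lemma \ref{shiu}. The range $q^{2/3}\leq X\leq q^3$ contributes $O(\Delta^2)$ to the $L^3$-norm of $\Sigma$. The other $X$ contribute $\ll q^\eps(q^{-1/9}+(R^2/q)^{1/3})\ll R^{2\eps}$.
\end{proof}

In the rest of this section we fix $0<\eta<1$ and $B>0$, put $\gamma=\eta^2/9$, and assume that
\begin{equation}\label{sparse}
\Delta\geq n^\eta,\qquad R\leq n^B .
\end{equation}

\begin{lemma}\label{offdiag}
For $2\leq Y\leq n$ we have $\|\Theta-\Theta^N\|_{L^2(\Sg(1/Y))}^2\ll RY^3n^{-\gamma}$.
\end{lemma}

\begin{proof}
As in \eqref{pointwise}, the frequencies divisible by $q/R$ contribute $O(q^{-1/2})$ to $\Theta$ and to $\Theta^N$, by \eqref{exceptional}. We discard them.

For $h\neq0$, split \eqref{coefficient} according to the dyadic sizes of the smaller and of the larger of $|m|$ and $|m+hq/R|$. The larger size $X$ satisfies $X\gg|h|q/R$. The range $X>q^2$ is negligible, by \eqref{crude} and the decay of $\omega$. By Lemmas \ref{density} and \ref{pairs}, the $L^2$-norm in $\kappa$ of the rest is
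\[
\ll|h|^\eps n^{-\gamma}\sum_{X\gg|h|q/R}\omega(Xy/q)^{1/2}\ll|h|^\eps n^{-\gamma}(1+|h|y/R)^{-10}.
\]
The sum of the squares over $h\neq0$ is $\ll n^{-2\gamma}(R/y)^{1+\eps}$. Apply Parseval's identity in $x$ and integrate over $y$.
\end{proof}

\begin{proposition}\label{sieve}
Under \eqref{sparse}, we have $\|\Theta_R^\circ\|_2^2\ll Rn^{-\gamma/7}$.
\end{proposition}

\begin{proof}
We first relate $M(x)$ to the mass $\mathfrak m(y)=\int_{\Sg(y)}\phi^2$. The integral $\int_K|(\kappa v)(t)|^2d\kappa$ is independent of the unit $t$. It is $\gg1$, because $\kappa v$ is supported on units for $\kappa\in K(R_0)$. Apply Parseval's identity to \eqref{expansion}, keep the integers prime to $p$, and use \eqref{W} and Lemma \ref{hecke}(3). This gives
\begin{equation}\label{mass}
M(q/y)\ll\Lambda q\,\mathfrak m(y)\qquad(y>0).
\end{equation}

Let $1\leq H\leq n$, and suppose that
\begin{equation}\label{hyp}
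\mathfrak m(y)\ll n^\eps/y\qquad\text{for }0<y\leq H .
\end{equation}
Then $M(X)\ll n^\eps\Lambda X$ for $X\geq q/H$. For $X<q/H$, Lemma \ref{hecke}(3) and \eqref{crude} give
\[
M(X)\ll n^\eps\Lambda X\min\bigl((q/XH)^{1/2},n^2\bigr).
\]
Hence the mean of $\Sigma(y,r)$ over $r$ is $\ll n^\eps\min((y/H)^{1/2},n^2)$ for $y\geq H/2$. The mean of $\Sigma(y,r)^2$ is at most $R$ times the square of this mean. Integrate over $y$, and use \eqref{pointwise}, \eqref{exceptional} and Lemma \ref{offdiag} with $Y=2$. We conclude that \eqref{hyp} implies
\begin{equation}\label{cusp}
\|\Theta\|_{L^2(\Sg(H/2))}^2\ll R\,(n^\eps/H+n^{-\gamma}).
\end{equation}

The multiplicity bound of Section \ref{s:adelic} shows that \eqref{hyp} holds with $H=1$. Thus $\|\Theta\|_2^2\ll Rn^\eps$. Now let $Y=n^{\gamma/3}$ and $H=\sqrt Y$. The lower bound for the multiplicity, Lemma \ref{offdiag} and \eqref{constant} give
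\begin{equation}\label{bulk}
Y\int_{\hgt\leq H}|\Theta^\circ|^2\ll\|\Theta-\Theta^N\|^2_{L^2(\Sg(1/Y))}+\|(\Theta^\circ)^N\|^2_{L^2(\Sg(0))}\ll Rn^\eps .
\end{equation}

Apply this with $R=R_0$. It shows that $P_{R_0}\phi^2-1=P_A\Theta_{R_0}^\circ$ has $L^2$-norm $O(n^\eps/H)$ on $\{\hgt\leq H\}$. For $1\leq y\leq H$ we deduce that
\[
\mathfrak m(y)=1-\int_{\hgt<y}P_{R_0}\phi^2\ll\frac1y+\frac{n^\eps}H .
\]
So \eqref{hyp} holds for $H=n^{\gamma/6}$. The proposition follows on adding \eqref{cusp} and \eqref{bulk}, since the residual part of $\Theta$ is bounded.
\end{proof}

\section{Estimating via $L$-functions}\label{s:L}

As $n$ is large, $\pi_p$ is a tempered principal series or a dihedral supercuspidal representation. For $p=2$, the exceptional supercuspidals with trivial central character have $n\leq7$ \cite[Proposition 3.9]{CNS}. So the parameter of $\pi_p$ is induced from a character of a quadratic \'etale algebra. The parameter of $\ad\pi_p$ is the sum of a character of order at most $2$ and the representation induced from the square of that inducing character. The second summand has conductor $\asymp q^2$.

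Let $\sigma$ be a cuspidal representation that occurs in $\Theta$. Its conductor $N_\sigma$ divides $R^2$, and we write $C_\sigma$ for its archimedean conductor. Let $\chi$ be a Dirichlet character modulo $R$, of conductor $N_\chi$. Since $R^2\leq q$, the description above gives
\begin{equation}\label{conductors}
\operatorname{cond}(\ad\pi\times\sigma)\asymp q^4N_\sigma,\qquad\operatorname{cond}(\ad\pi\times\chi)\asymp q^2N_\chi .
\end{equation}

\begin{lemma}\label{shell}
Give $K$ volume one. For unit vectors $w,w'\in\pi_p$ and $j\geq0$, we have
\[
\int_{Ka(p^j)K}|\langle gw,w'\rangle|^2\,dg\ll(j+1)^2/q .
\]
\end{lemma}

\begin{proof}
If $\pi_p$ is supercuspidal, then its formal degree is $\asymp\operatorname{cond}(\ad\pi_p)^{1/2}\asymp q$ \cite{HII}, and the claim is Schur orthogonality.

Otherwise $\pi_p=\chi_0\boxplus\chi_0^{-1}$. Realise the circle of representations $\chi_0|\cdot|^{it}\boxplus\chi_0^{-1}|\cdot|^{-it}$ on one space of functions on $K$. The Plancherel density is constant on this circle, of size $\asymp\operatorname{cond}(\chi_0^2)\asymp q$. By the Plancherel theorem, each Fourier coefficient in $t$ of the matrix coefficient has squared norm $O(1/q)$ in $L^2(G(\Q_p))$. On $Ka(p^j)K$, the matrix coefficient is a Laurent polynomial in $p^{it}$ with exponents in $[-j,j]$. The claim follows from the triangle inequality.
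\end{proof}

Let $\Theta_\sigma$ and $\Theta_{\mathrm{Eis}}$ be the projections of $\Theta$ to $\sigma$ and to the continuous spectrum. Ichino's formula \cite{Ichino} expresses the Hermitian form $\varphi\mapsto|\langle\Theta,\varphi\rangle|^2$ on $\sigma$ as a constant of size $\asymp1$, times
\[
\frac{L^{(p)}(\frac12,\sigma)L^{(p)}(\frac12,\ad\pi\times\sigma)}{\Lambda^2L^{(p)}(1,\ad\sigma)},
\]
times the tensor product of two local Hermitian forms. These are
\[
\frac1{d_R^2}\sum_{i,i'}\int_{G(\Q_p)}|\langle gw_i,w_{i'}\rangle|^2\langle gw,w\rangle\,dg\quad\text{and}\quad\int_{G(\mathbb R)}|\langle gv_\infty,v_\infty\rangle|^2\langle gw,w\rangle\,dg,
\]
where $v_\infty$ is the archimedean component of $\phi$.

At $p$ we need only $K(R)$-invariant unit vectors $w$. They satisfy $|\langle gw,w\rangle|\ll\min(1,R^3p^{-j/4})$ on $Ka(p^j)K$, by the standard bounds for matrix coefficients \cite[\S2.5]{MV}. Lemma \ref{shell} therefore bounds the first form by $O(R^\eps/q)$.

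At infinity we need only the weights $0$ and $\pm2k$. The second integral converges absolutely by the Kim--Sarnak bound, also after differentiation. Integration by parts with the Casimir operator bounds it by $O(C_\sigma^{-D})$ for any fixed $D$.

Together with $L^{(p)}(1,\ad\sigma)\gg(RC_\sigma)^{-\eps}$ \cite{HL}, this gives
\begin{equation}\label{ichino}
\|\Theta_\sigma\|_2^2\ll\frac{R^\eps}{q\Lambda^2C_\sigma^D}\bigl|L(\tfrac12,\sigma)L(\tfrac12,\ad\pi\times\sigma)\bigr| .
\end{equation}

For Eisenstein series we use Rankin--Selberg unfolding. The squared local integral at $p$ is again the Hermitian form above \cite[Lemma 3.4.2]{MV}. The integral at infinity is a Mellin transform of $|W|^2$, and decays rapidly. With $L(1+2it,\chi^2)^{-1}\ll(R+|t|)^\eps$, we obtain
\begin{equation}\label{eis}
\|\Theta_{\mathrm{Eis}}\|_2^2\ll\frac{R^\eps}{q\Lambda^2}\sum_{\chi\bmod R}\int_{\mathbb R}\bigl|L(\tfrac12+it,\chi)L(\tfrac12+it,\ad\pi\times\chi)\bigr|^2\frac{dt}{(1+|t|)^D}.
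\end{equation}

\begin{proposition}\label{spectral}
There are absolute constants $0<\delta_0,\delta_1\leq\frac1{10}$ such that, for any fixed $D$,
\begin{enumerate}
\item $\|\Theta_\sigma\|_2^2\ll\Delta^2R^{1-\delta_1}n^{-\delta_0}C_\sigma^{-D}$;
\item $\|\Theta^\circ\|_2^2\ll\Delta^2R^3n^{-\delta_0}$;
\item $\|\Theta_{\mathrm{Eis}}\|_2^2\ll\Delta^4R^{9/10}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Soundararajan and Thorner \cite[Corollary 2.7]{ST} prove that, for unitary cuspidal $\Pi,\Pi'$ of bounded rank,
\[
L(\tfrac12,\Pi\times\Pi')\ll|L(\tfrac32,\Pi\times\Pi')|^2\,C^{1/4}(\log C)^{-\delta_0},
\]
where $C$ is the analytic conductor of $\Pi\times\Pi'$. We apply this with $\Pi$ running through the cuspidal constituents of $\ad\pi$. The values at $3/2$ are bounded, by the Kim--Sarnak bound. By \eqref{conductors},
\begin{equation}\label{weak}
\begin{aligned}
L(\tfrac12,\ad\pi\times\sigma)&\ll qR^{1/2}n^{-\delta_0}C_\sigma^{O(1)},\\
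L(\tfrac12+it,\ad\pi\times\chi)&\ll q^{1/2}N_\chi^{1/4}n^{-\delta_0}(1+|t|)^{O(1)}.
\end{aligned}
\end{equation}

Michel and Venkatesh \cite[Theorem 1.1]{MV} prove that $L(\frac12,\sigma)\ll(N_\sigma C_\sigma)^{1/4-\delta_1}$ for an absolute $\delta_1>0$. Inserting these bounds and \eqref{Delta} in \eqref{ichino} proves (1).

There are $O(R^{2+\eps}X^{O(1)})$ representations $\sigma$ with $C_\sigma\leq X$. So (2) follows from (1), \eqref{eis}, \eqref{weak} and the convexity bound for $L(s,\chi)$.

For (3) we use Burgess's bound $|L(\frac12+it,\chi)|^2\ll R^{3/8+\eps}(1+|t|)^{O(1)}$ \cite{Burgess}. It then suffices to show that
\begin{equation}\label{second}
\sum_{\chi\bmod R}|L(\tfrac12+it,\ad\pi\times\chi)|^2\ll(\Lambda\Delta^2)^2qR^{1/2}(1+|t|)^{O(1)} .
\end{equation}
Note that $\Lambda\Delta^2\gg1$. The $O(1)$ characters with $\chi^2=1$ are covered by \eqref{weak}. For the others the $L$-function is entire and has trivial Euler factor at $p$.

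Group these characters by their parity and by $N_1=\operatorname{cond}(\ad\pi\times\chi)$, which is a power of $p$ with $q^2\ll N_1\ll q^2R$. Within a group, the approximate functional equation \cite[Theorem 5.3]{IK} gives two sums of effective length $N_1^{1/2}(1+|t|)^{3/2}$, whose weights do not depend on $\chi$. By orthogonality of characters, a dyadic piece of length $X$ has second moment $O(X\|\mathcal G(X,\cdot)\|_2^2)$. Lemma \ref{shiu} and Minkowski's inequality bound the contribution of the group by $(\Lambda\Delta^2)^2N_1^{1/2}(1+|t|)^{O(1)}$. Summing over $N_1$ proves \eqref{second}.
\end{proof}

\section{Amplification}\label{s:amp}

Lemma \ref{cubic} and the Cauchy--Schwarz inequality give
\begin{equation}\label{trivial}
\|\Theta\|_2^2\leq\Bigl(\int\Theta^3\Bigr)^{1/2}\ll\Delta^3R^{1+\eps}.
\end{equation}
We now save a power of $R$.

\begin{proposition}\label{power}
There is an absolute constant $0<\delta_2<1$ such that $\|\Theta_R\|_2^2\ll\Delta^4R^{1-\delta_2}$ for all admissible $R$.
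\end{proposition}

By \eqref{trivial} we may assume that $R$ is large. Put $Z=R^{\delta_1/10}$. Choose a set $\mathcal P$ of $\asymp Z/\log Z$ primes in $[Z,2Z]$, with equally many in each reduced class modulo $8p$. Let $T_m$ be the Hecke operators, normalised to have eigenvalue $\lambda(m)$ on $\pi$, and put
\[
\mathcal A=\frac1{|\mathcal P|}\sum_{\ell\in\mathcal P}(T_\ell+T_{\ell^2}).
\]
This operator is self-adjoint, preserves positivity, and has norm $O(Z)$ on $L^2(\X)$.

\begin{lemma}\label{kato}
We have $\int\Theta^{3/2}\leq\|\mathcal A\Theta\|_2$.
\end{lemma}

\begin{proof}
The function $\Theta^{1/2}$ is the length of the vector $d_R^{-1/2}(\phi_{w_i})_i$. Each coordinate has eigenvalue $\lambda(m)$ under $T_m$ for $p\nmid m$. The triangle inequality therefore gives $|\lambda(m)|\Theta^{1/2}\leq T_m\Theta^{1/2}$.

As in \cite{IS}, the relation $\lambda(\ell)^2-\lambda(\ell^2)=1$ gives $|\lambda(\ell)|+|\lambda(\ell^2)|\geq1$. Hence $\Theta^{1/2}\leq\mathcal A\Theta^{1/2}$ pointwise. Since $\|\Theta^{1/2}\|_2=1$, we obtain
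\[
\int\Theta^{3/2}\leq\langle\mathcal A\Theta^{1/2},\Theta\rangle=\langle\Theta^{1/2},\mathcal A\Theta\rangle\leq\|\mathcal A\Theta\|_2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{few}
There is an absolute constant $\beta>0$ with the following property. For all but $O(Z)$ of the cuspidal $\sigma$ with $N_\sigma\mid R^2$ and $C_\sigma\leq R$, the eigenvalue of $\mathcal A$ on $\sigma$ is $O(Z^{-\beta}\log Z)$.
\end{lemma}

\begin{proof}
We use the large sieve of Thorner and Zaman \cite[Theorem 1.1]{TZ} in the following form. There is an absolute constant $C$ such that
\[
\sum_\Pi\Bigl|\sum_{m\leq X}x_m\lambda_\Pi(m)\Bigr|^2\ll(XQ)^\eps(X+Q^C)\sum_m|x_m|^2 .
\]
Here $\Pi$ runs over the cuspidal representations of $\mathrm{GL}_2$ and $\mathrm{GL}_3$ over $\Q$ with central character of finite order and analytic conductor at most $Q$.

We have $\lambda_\sigma(\ell^2)=\lambda_{\ad\sigma}(\ell)$. A one-dimensional constituent of $\ad\sigma$ is a non-trivial quadratic character that is unramified outside $p$, so it sums to zero over $\mathcal P$. It therefore suffices to bound $\sum_{\ell\in\mathcal P}\lambda_\Pi(\ell)$, where $\Pi$ is $\sigma$ or a constituent of $\ad\sigma$ of rank at least two. Such a constituent determines $\ad\sigma$, which determines $\sigma$ up to a quadratic twist \cite[Theorem 4.1.2]{Rama}. Thus each $\Pi$ arises from $O(1)$ representations $\sigma$. Its analytic conductor is at most $Q=R^{C'}$, with $C'$ absolute.

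Let $j$ be the least integer with $Z^j\geq Q^C$. It is an absolute constant. Put $\beta=1/(10j)$, and suppose that $|\sum_{\ell\in\mathcal P}\lambda_\Pi(\ell)|\geq Z^{1-\beta}$. For $2\leq i\leq j$ we have
\[
\sum_{\ell\in\mathcal P}|\lambda_\Pi(\ell)|^i\ll Z^{1+7i/32}\leq Z^{3i/4}.
\]
Newton's identities then give $|\sum_m\lambda_\Pi(m)|\gg Z^{j(1-\beta)}$, where $m$ runs over the products of $j$ distinct primes of $\mathcal P$. By the large sieve with $X=(2Z)^j$, the number of such $\Pi$ is $\ll R^\eps Z^{2j\beta}\ll Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{power}]
Expand $\|\mathcal A\Theta\|_2^2$ spectrally. We use $\|\mathcal A\|\ll Z$ and Proposition \ref{spectral} for the residual spectrum, for the continuous spectrum, for the $\sigma$ with $C_\sigma>R$, and for the exceptions in Lemma \ref{few}. For the remaining $\sigma$ we use that lemma and \eqref{trivial}. This gives
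\[
\|\mathcal A\Theta\|_2^2\ll Z^2\bigl(\Delta^4R^{9/10}+Z\Delta^2R^{1-\delta_1}\bigr)+Z^{-\beta}\Delta^3R^{1+\eps}\ll\Delta^4R^{1-\delta_3}
\]
with $\delta_3>0$ absolute. By H\"older's inequality and Lemmas \ref{kato} and \ref{cubic},
\[
\int\Theta^2\leq\Bigl(\int\Theta^{3/2}\Bigr)^{2/3}\Bigl(\int\Theta^3\Bigr)^{1/3}\ll\Delta^{10/3}R^{1-\delta_3/3+\eps}.\qedhere
\]
\end{proof}

\section{The proof of Proposition \ref{key}}\label{s:end}

The bounds for $\|\Theta_R\|_3$ and $\|\Theta_R\|_\infty$ follow from Lemma \ref{cubic}, since $\Delta\ll n$. For the remaining bound, put $\vartheta=\delta_2/10$, $\eta=\vartheta\delta_0/8$ and $B=10/\delta_2$.

Suppose first that $\Delta\leq n^\eta$. Take the geometric mean of Proposition \ref{spectral}(2) and Proposition \ref{power}, with weights $\vartheta$ and $1-\vartheta$. This gives
\[
\|\Theta_R^\circ\|_2^2\ll\Delta^4R^{1+2\vartheta-(1-\vartheta)\delta_2}n^{-\vartheta\delta_0}\ll R^{1-\delta_2/2}n^{-\vartheta\delta_0/2}.
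\]

Now suppose that $\Delta>n^\eta$. If $R\leq n^B$, then Proposition \ref{sieve} gives
\[
\|\Theta_R^\circ\|_2^2\ll Rn^{-\gamma/7}\leq R\,(nR)^{-\gamma/(7B+7)}.
\]
If $R>n^B$, then Proposition \ref{power} gives
\[
\|\Theta_R^\circ\|_2^2\ll n^4R^{1-\delta_2}\leq n^{-1}R^{1-\delta_2/2}.
\]
All the exponents are absolute. This proves Proposition \ref{key}, and with it Theorems \ref{main} and \ref{weighted}. \qed

\begin{thebibliography}{99}

\bibitem{BKY} V. Blomer, R. Khan and M. Young, \emph{Distribution of mass of holomorphic cusp forms}, Duke Math. J. \textbf{162} (2013), 2609--2644.

\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003), 153--171.

\bibitem{Burgess} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London Math. Soc. \textbf{13} (1963), 524--536.

\bibitem{BK} J. Buttcane and R. Khan, \emph{On the fourth moment of Hecke--Maass forms and the random wave conjecture}, Compos. Math. \textbf{153} (2017), 1479--1511.

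\bibitem{CNS} K. \v{C}esnavi\v{c}ius, M. Neururer and A. Saha, \emph{The Manin constant and the modular degree}, J. Eur. Math. Soc. \textbf{26} (2024), 573--637.

\bibitem{Fischer} M. Fischer, \emph{$L^4$-norms of automorphic forms in the depth aspect}, arXiv:2602.19646.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024), 875--917.

\bibitem{HII} K. Hiraga, A. Ichino and T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. \textbf{21} (2008), 283--304.

\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. \textbf{140} (1994), 161--181.

\bibitem{HR} J. Hoffstein and D. Ramakrishnan, \emph{Siegel zeros and cusp forms}, Int. Math. Res. Not. (1995), 279--308.

\bibitem{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. \textbf{172} (2010), 1517--1528.

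\bibitem{HNS} Y. Hu, P. D. Nelson and A. Saha, \emph{Some analytic aspects of automorphic forms on $\mathrm{GL}(2)$ of minimal type}, Comment. Math. Helv. \textbf{94} (2019), 767--801.

\bibitem{Huang} B. Huang, \emph{Effective quantum unique ergodicity on the modular surface}, arXiv:2612.22318.

\bibitem{HK} P. Humphries and R. Khan, \emph{On the random wave conjecture for dihedral Maa{\ss} forms}, Geom. Funct. Anal. \textbf{30} (2020), 34--125.

\bibitem{Ichino} A. Ichino, \emph{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. \textbf{145} (2008), 281--307.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995), 301--320.

\bibitem{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, Ann. of Math. \textbf{204} (2026), 741--775.

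\bibitem{Kim} H. H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with appendices by D. Ramakrishnan and by H. H. Kim and P. Sarnak, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

\bibitem{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES \textbf{111} (2010), 171--271.

\bibitem{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. \textbf{180} (1998), 119--144.

\bibitem{Nelson} P. D. Nelson, \emph{Microlocal lifts and quantum unique ergodicity on $\mathrm{GL}_2(\Q_p)$}, Algebra Number Theory \textbf{12} (2018), 2033--2064.

\bibitem{Rama} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. \textbf{152} (2000), 45--111.

\bibitem{Saha} A. Saha, \emph{Hybrid sup-norm bounds for Maass newforms of powerful level}, Algebra Number Theory \textbf{11} (2017), 1009--1045.

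\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.

\bibitem{Sound} K. Soundararajan, \emph{Quantum unique ergodicity for $\mathrm{SL}_2(\Z)\backslash\mathbb H$}, Ann. of Math. \textbf{172} (2010), 1529--1538.

\bibitem{ST} K. Soundararajan and J. Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, with an appendix by F. Brumley, Duke Math. J. \textbf{168} (2019), 1231--1268.

\bibitem{TZ} J. Thorner and A. Zaman, \emph{An unconditional $\mathrm{GL}_n$ large sieve}, Adv. Math. \textbf{378} (2021), 107529.

\bibitem{Zenz} P. Zenz, \emph{Effective quantum unique ergodicity for Hecke--Maass cusp forms}, arXiv:2612.24668.

\bibitem{Zhu} T. Zhu, \emph{The random wave conjecture for the fourth moment of Hecke--Maass forms}, arXiv:2612.39693.

\bibitem{Zygmund} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. \textbf{50} (1974), 189--201.

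\end{thebibliography}

\end{document}
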